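\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}

\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\noindent\textit{Proof.}}{\hfill q.e.d.\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Convex projective structures on branched covers of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

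\begin{abstract}
\noindent We consider closed hyperbolic cone-manifolds of dimension $n\geq 3$ whose singular locus is the common boundary of $N$ totally geodesic hypersurfaces. If $N\geq 6$ and consecutive hypersurfaces meet at acute angles, we prove that the underlying manifold carries a convex projective structure, whatever the cone-angle is. This applies to the cyclic branched covers of Gromov and Thurston, of every degree, over hyperbolic manifolds with dihedral symmetry of order at least $6$. It follows that in each dimension $n\geq4$ closed strictly convex projective manifolds do not admit uniformly pinched metrics of negative curvature.
\end{abstract}

\section{Introduction}

A convex projective manifold is a quotient $\Omega/\Gamma$, where $\Omega\subset\R P^n$ is an open set which is bounded and convex in some affine chart, and $\Gamma\subset\PGL_{n+1}(\R)$ is a discrete group acting freely on $\Omega$. It is called strictly convex if $\partial\Omega$ contains no segment. Hyperbolic manifolds are the examples where $\Omega$ is an ellipsoid. By a theorem of Y.\ Benoist, a closed convex projective manifold is strictly convex if and only if its fundamental group is word-hyperbolic, cf.~\cite{Be1}. One would like to know which closed manifolds of negative curvature arise in this way.

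The basic test cases are the manifolds of M.\ Gromov and W.\ Thurston, cf.~\cite{GT}. One starts from a closed hyperbolic $n$-manifold $V$ which a dihedral group of isometries cuts into $2m$ wedges of angle $\pi/m$ around a submanifold $\Sigma$ of codimension $2$. Gluing $2k$ of these wedges around $\Sigma$ gives a closed manifold $M_{k,m}$ with a hyperbolic cone-metric of cone-angle $2\pi k/m$. For $k=dm$ it is the $d$-fold cyclic cover of $V$ branched along $\Sigma$.

The known geometric structures on these manifolds depend on the size of the cone-angle. Among the examples with cone-angle less than $2\pi$, Gromov and Thurston found flat conformal structures, and M.\ Kapovich found strictly convex projective structures, cf.~\cite{Ka}. The latter showed that in every dimension $n\geq4$ a closed strictly convex projective manifold need not admit a hyperbolic metric, after Benoist had done so for $n=4$, cf.~\cite{Be2}. For cone-angles greater than $2\pi$, D.\ Monclair, J.-M.\ Schlenker and N.\ Tholozan constructed anti-de Sitter structures on $M_{k,m}\times\R$, cf.~\cite{MST}. To our knowledge it has remained open whether the examples with cone-angle greater than $2\pi$, and in particular the branched covers, carry convex projective structures when $n\geq4$.

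We show that they do as soon as $m\geq3$. The symmetry itself plays no role. What we use is a family of totally geodesic hypersurfaces, the {\em pages}, which have the singular locus as their common boundary. We call a cone-manifold with such a family a {\em hyperbolic book}, cf.~Definition \ref{book}. The general result is the following:

\begin{thm}\label{main}
Let $M$ be a hyperbolic book of dimension $n\geq3$ with $N\geq6$ pages, such that the angles $\alpha_1,\ldots,\alpha_N$ between consecutive pages are less than $\pi/2$. Let $\vartheta=\alpha_1+\ldots+\alpha_N$ be the cone-angle. Then:
\begin{enumerate}
\item $M$ carries a convex projective structure. It is strictly convex if $\vartheta\geq2\pi$.
\item If $\vartheta\neq2\pi$, then $M$ carries a continuous family of convex projective structures with pairwise non-conjugate holonomies, parametrized by a real-analytic manifold of dimension $N-4$.
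\end{enumerate}
\end{thm}

The theorem is not perturbative. The cone-angle may be arbitrarily large or small, and nothing is assumed about the width of a tube around the singular locus.

The structures are obtained by projective bending, in the sense of D.\ Johnson and J.\ Millson \cite{JM}, along all pages at once. The singularity disappears if a certain product of $2\times2$ matrices closes up with winding number one. This reduction is the one used in \cite{Ka}, and it follows the conformal construction in \cite{GT}. Bending of hyperbolic manifolds with corners is also the basis of the work of P.-L.\ Blayac and G.\ Viaggi on non-strictly convex examples, cf.~\cite{BV}.

Two points have to be settled. The first is convexity. We observe that the Lorentzian quadratic forms of the hyperbolic pieces fit together to a $C^1$-function on the cone over $M$, for bending parameters of any size. This allows us to run J.-L.\ Koszul's convexity argument, cf.~\cite{Ko}. The second is the closing condition. We prescribe the directions which the pages should have after bending. The condition then says that a nonnegative $N\times N$ matrix has Perron--Frobenius eigenvalue $1$, and this can be arranged by the intermediate value theorem.

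For the manifolds of Gromov and Thurston we can say exactly when bending succeeds:

\begin{thm}\label{GTthm}
Let $n\geq3$ and $k,m\geq2$. The cone-manifold $M_{k,m}$ can be bent along its $2k$ pages into a nonsingular projective manifold if and only if $k=m$ or $k,m\geq3$. Every projective structure obtained in this way is convex.
\end{thm}

\begin{cor}[branched covers]\label{covers}
Let $m\geq3$ and $d\geq2$. Then the $d$-fold cyclic branched cover $M_{dm,m}$ of $V$ carries a family of strictly convex projective structures of dimension $2dm-4$.
\end{cor}

One member of this family is explicit. We bend by the factor $e^{2\tau}$ along $dm$ consecutive pages and by $e^{-2\tau}$ along the others, where
$$
\cosh\tau=\frac{\cos(\pi/dm)}{\cos(\pi/m)}\,.
$$
Since the degree is arbitrary, the pinching theorem of \cite{GT} applies:

\begin{cor}[no uniform pinching]\label{pinching}
For every $n\geq4$ and $a\geq1$ there is a closed strictly convex projective $n$-manifold which admits no Riemannian metric with sectional curvature in $[-a,-1]$.
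\end{cor}

We do not decide whether the manifolds excluded by Theorem \ref{GTthm}, or branched covers along submanifolds which are not the binding of a book with acute angles, carry convex projective structures of some other origin. Nor do we claim that all deformations of our structures are bendings.

\section{Hyperbolic books}

Throughout $n\geq3$, and indices $i$ are taken modulo $N$. We write $\R^{n,1}=\R^2\oplus\R^{n-2,1}$, with quadratic form
$$
q(x,z)=|x|^2+\langle z,z\rangle\,,
$$
and we let $\Hyp^n$ be the future sheet of $\{q=-1\}$. Let $p(\theta)=(\cos\theta,\sin\theta)$.

Given $N\geq3$ and $\alpha_1,\ldots,\alpha_N\in(0,\pi)$, consider the sectors
$$
S_i=\{r\,p(\theta)\,\vert\, r\geq0,\ 0\leq\theta\leq\alpha_i\}\subset\R^2
$$
and the wedges $\Hyp^n\cap(S_i\times\R^{n-2,1})$. We glue the face $\theta=\alpha_{i-1}$ of the $(i-1)$-st wedge to the face $\theta=0$ of the $i$-th wedge, matching the coordinates $(r,z)$. Call the resulting length space $\Hyp(\alpha)$. Its {\em binding} is the set $\{x=0\}$. Its $i$-th {\em page} is the face just described, cooriented towards the $i$-th wedge.

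\begin{Def}\label{book}
A {\em hyperbolic book} with angles $\alpha_1,\ldots,\alpha_N$ is a closed connected $n$-manifold $M$ with a length metric, together with compact cooriented hypersurfaces $V_1,\ldots,V_N$, the {\em pages}, such that:
\begin{enumerate}
\item The $V_i$ have disjoint interiors and a common boundary $\Sigma\neq\emptyset$, the {\em binding}.
\item $M\setminus\Sigma$ is hyperbolic and the $V_i\setminus\Sigma$ are totally geodesic.
\item Each point of $\Sigma$ has a neighbourhood isometric to an open subset of $\Hyp(\alpha)$, by an isometry which respects the binding and the numbered, cooriented pages.
\end{enumerate}
\end{Def}

Thus $M$ is a hyperbolic cone-manifold with cone-angle $\vartheta=\sum\alpha_i$ along $\Sigma$.

\begin{lemma}\label{wordhyp}
If $\vartheta\geq2\pi$, then $\pi_1M$ is word-hyperbolic.
\end{lemma}
\begin{pf}
The link of a point of $\Sigma$ is the spherical join of $S^{n-3}$ with a circle of length $\vartheta$, which is CAT(1). Hence the compact space $M$ is locally CAT($-1$), and its universal cover is CAT($-1$), cf.~\cite[Ch.~II.3--II.5]{BH}.
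\end{pf}

The main examples are as follows. For all $n\geq3$ and $m\geq2$ there is a closed hyperbolic $n$-manifold $V$ with an isometric action of the dihedral group of order $2m$, which has a fundamental domain $W$ bounded by two totally geodesic hypersurfaces meeting at the angle $\pi/m$ along their common boundary $\Sigma$, cf.~\cite{GT}, see also \cite{Ka} and \cite{MST}. The {\em Gromov--Thurston manifold} $M_{k,m}$ consists of $2k$ copies of $W$ in cyclic order, where consecutive copies are glued by the identity, alternately along the two faces. It is a hyperbolic book with $N=2k$ and $\alpha_i=\pi/m$. We have $M_{m,m}=V$, and $M_{dm,m}$ is a $d$-fold cyclic cover of $V$ branched along $\Sigma$.

The following result enters only in Corollary \ref{pinching}.

\begin{thm}{\rm\cite{GT}}\label{GTpinching}
Let $n\geq4$, and fix $V$, $m$ and $a\geq1$. If $d$ is large enough, then $M_{dm,m}$ admits no Riemannian metric with sectional curvature in $[-a,-1]$.
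\end{thm}

\section{Bending}

\subsection{The closing condition}

Let $R_\alpha$ be the rotation of $\R^2$ by $\alpha$ and let $D(\mu)=\diag(1,\mu)$. For a vector $\lambda=(\lambda_1,\ldots,\lambda_N)$ of positive numbers we define matrices $A_1,\ldots,A_{N+1}$ by
\begin{equation}\label{rec}
A_1=I\,,\qquad A_{i+1}=A_i\,R_{\alpha_i}D(\lambda_{i+1})\,.
\end{equation}
They have positive determinant, and $A_{i+1}p(0)=A_i\,p(\alpha_i)$. The convex sectors $A_1S_1,\ldots,A_NS_N$ therefore follow each other counterclockwise.

\begin{Def}\label{adm}
We call $\lambda$ {\em admissible} if $A_{N+1}=I$ and the angles of the sectors $A_1S_1,\ldots,A_NS_N$ add up to $2\pi$. The set of admissible vectors is denoted by $\B$. We say that a book {\em can be bent into a nonsingular projective manifold} if $\B\neq\emptyset$.
\end{Def}

For admissible $\lambda$ the sectors $A_iS_i$ tile the plane, and taking determinants gives
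\begin{equation}\label{det}
\lambda_1\cdots\lambda_N=1\,.
\end{equation}

It is convenient to express the condition by the vectors $x_i=A_i\,p(0)$. Put $c_i=\cos\alpha_i$ and $s_i=\sin\alpha_i$.

\begin{lemma}\label{polygon}
The vector $\lambda$ is admissible if and only if there are $x_1,\ldots,x_N\in\R^2\setminus\{0\}$ such that the counterclockwise angles $\beta_i$ from $x_i$ to $x_{i+1}$ lie in $(0,\pi)$ and add up to $2\pi$, and such that for all $i$
\begin{equation}\label{three}
\frac{x_{i+1}-c_ix_i}{s_i}=\lambda_i\,\frac{c_{i-1}x_i-x_{i-1}}{s_{i-1}}\,.
\end{equation}
\end{lemma}
\begin{pf}
Given a cyclic sequence $(x_i)$, let $A_i$ be the linear map with $A_i\,p(0)=x_i$ and $A_i\,p(\alpha_i)=x_{i+1}$. The columns of $A_i$ are $x_i$ and $(x_{i+1}-c_ix_i)/s_i$. The columns of $A_{i-1}R_{\alpha_{i-1}}$ are $x_i$ and $(c_{i-1}x_i-x_{i-1})/s_{i-1}$. Hence (\ref{three}) is equivalent to $A_i=A_{i-1}R_{\alpha_{i-1}}D(\lambda_i)$. The conditions on $(x_i)$ are invariant under $\GL_2^+(\R)$, so we may normalize $A_1=I$. Both implications follow.
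\end{pf}

\subsection{The bent structure}

Let $M$ be a hyperbolic book and $\lambda\in\B$. We construct an affine structure on
$$
X=M\times(0,\infty)\,.
$$
The second coordinate is denoted by $t$, and the group $\R_+$ acts on $X$ by scaling $t$. For a hyperbolic chart $\varphi$ with values in $\Hyp^n\subset\R^{n,1}$ we put $\hat\varphi(y,t)=t\varphi(y)$. For a unit spacelike vector $\nu$ let
$$
B_\nu(\mu)v=v+(\mu-1)\langle v,\nu\rangle\nu\,.
$$
We use three types of charts.

\begin{enumerate}
\item[(I)] Over the complement of the pages we take the maps $\hat\varphi$.
\item[(II)] Near a point of $V_i\setminus\Sigma$ let $\varphi$ be a hyperbolic chart which sends $V_i$ into $\nu^\perp$, where $\nu$ gives the coorientation. We take the map which equals $\hat\varphi$ where $\langle\varphi,\nu\rangle\leq0$, and $B_\nu(\lambda_i)\hat\varphi$ where $\langle\varphi,\nu\rangle\geq0$.
\item[(III)] Near a point of $\Sigma$ choose an isometry into $\Hyp(\alpha)$ as in Definition \ref{book}, and let $\varphi_i$ be its restriction to the $i$-th wedge, with values in $\Hyp^n\cap(S_i\times\R^{n-2,1})$. We take the map which equals $(A_i\oplus I)\hat\varphi_i$ over the $i$-th wedge.
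\end{enumerate}

\begin{lemma}\label{atlas}
These maps form an atlas on $X$. The charts commute with scaling, and the transition maps are locally given by elements of $\GL_{n+1}(\R)$.
\end{lemma}
\begin{pf}
A map of type II is a homeomorphism onto an open set, since $B_\nu(\lambda_i)$ fixes $\nu^\perp$ pointwise and preserves its two sides. A map of type III is well defined since $A_{i-1}p(\alpha_{i-1})=A_i\,p(0)$. It is a homeomorphism onto an open set since the sectors $A_iS_i$ tile the plane. All charts clearly commute with scaling.

Away from the pages every chart is locally a linear map composed with a chart of type I, so the transition maps are linear there. Two charts of type II differ at a point of $V_i\setminus\Sigma$ by an element $g\in\Or(n,1)$, because $gB_\nu(\lambda_i)=B_{g\nu}(\lambda_i)g$.

Next we compare type III with type II at a point of $V_i\setminus\Sigma$. The map $\varphi$ which equals $(R_{-\alpha_{i-1}}\oplus I)\varphi_{i-1}$ on the $(i-1)$-st wedge and $\varphi_i$ on the $i$-th wedge is a hyperbolic chart near this point. For this chart $B_\nu(\lambda_i)=D(\lambda_i)\oplus I$. By (\ref{rec}), the chart of type III is the associated chart of type II followed by $A_{i-1}R_{\alpha_{i-1}}\oplus I$. For $i=1$ this uses $A_{N+1}=A_1$.

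Finally, two isometries into $\Hyp(\alpha)$ near a point of $\Sigma$ differ on each wedge by an element of $\Or(n,1)$ which fixes the normals of both faces. It has the form $I\oplus g$, and $g$ is the same for all wedges since it is determined on the binding. As $I\oplus g$ commutes with $A_i\oplus I$, it is also the transition map between the two charts of type III.
\end{pf}

Dividing by $\R_+$ we obtain a projective structure on $M$. We call it the {\em bent structure} and denote its holonomy representation by $\hol_\lambda$.

\begin{rem}
The smooth structure defined by these charts is the usual one up to diffeomorphism. Indeed, in the coordinates $(x,z)$ normalized by $\langle z,z\rangle=-1$, a neighbourhood of $\Sigma$ is the product of $\Sigma$ with a disc, and bending changes only the coordinates on the disc. Outside a smaller product neighbourhood it changes only the collars used for gluing along the pages. By uniqueness of collars the two smooth structures on this exterior are related by a diffeomorphism which on the boundary $\Sigma\times S^1$ moves only the second factor. It therefore extends over the product neighbourhood.
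\end{rem}

\section{Convexity}

In this section we prove that every bent structure is convex. The argument is Koszul's, cf.~\cite{Ko}, see also \cite{Go} and \cite{CLT}. We give it in full, because our convex function is not of class $C^2$. By a geodesic in $X$ we mean a curve which is affinely parametrized and straight in the charts.

\subsection{A convex function}

Let $f=-\log t:X\rightarrow\R$.

\begin{lemma}\label{C1}
The function $f$ is of class $C^1$ in the affine charts.
\end{lemma}
\begin{pf}
It is enough to consider $t^2$. In a chart of type I we have $t^2=-q(v)$. In a chart of type II the same holds where $\langle v,\nu\rangle\leq0$, while on the other side
$$
t^2=-q\bigl(B_\nu(\lambda_i)^{-1}v\bigr)=-q(v)+(1-\lambda_i^{-2})\langle v,\nu\rangle^2\,.
$$
The two expressions agree to first order along $\nu^\perp$. In a chart of type III we have
$$
t^2=-\langle z,z\rangle-|A_i^{-1}x|^2\qquad\text{for }x\in A_iS_i\,.
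$$
This is $C^1$ for $x\neq0$ by the previous cases and Lemma \ref{atlas}. The last term is $O(|x|^2)$ and its derivative is $O(|x|)$, so it is $C^1$ at $x=0$ as well.
\end{pf}

Since $X/\R_+=M$ is compact, we can choose a Riemannian metric $\|\cdot\|$ on $X$ which is smooth in the affine charts and invariant under scaling.

\begin{lemma}\label{hess}
There is $\delta>0$ such that along every geodesic $\gamma$ the functions $f$ and $t$ are $C^1$ and piecewise smooth, and satisfy
$$
f''\geq\delta\,\|\gamma'\|^2\qquad\text{and}\qquad t''\leq0
$$
outside a discrete set. In particular $f$ is convex and $t$ is concave along $\gamma$.
\end{lemma}
\begin{pf}
In each chart the pages cut $\R^{n+1}$ into finitely many closed convex cones, and a segment meets each of them in an interval. So $\gamma$ is locally a finite union of arcs, each of which is a straight line $s\mapsto t(s)y(s)$ in $\R^{n,1}$ after a linear change of coordinates, where $y(s)\in\Hyp^n$. On such an arc $q(\gamma')=-t'^2+t^2|y'|^2$ and $(t^2)''=-2q(\gamma')$. Therefore
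$$
t''=-t\,|y'|^2\qquad\text{and}\qquad f''=\frac{t'^2}{t^2}+|y'|^2\,.
$$
The last expression is a positive definite quadratic form in $\gamma'$. It is continuous on each of the closed cones and invariant under scaling. Covering $M\times\{1\}$ by finitely many compact subsets of chart domains, we obtain $\delta$. The remaining assertions follow from Lemma \ref{C1}.
\end{pf}

\begin{lemma}\label{blowup}
Let $\gamma:[0,b)\rightarrow X$ be a geodesic with $b<\infty$. If $f$ is bounded above along $\gamma$, then $\gamma$ extends to $[0,b]$.
\end{lemma}
\begin{pf}
The group $\R_+$ acts cocompactly by affine isometries. Hence there is $\varepsilon>0$ such that every geodesic with initial speed at most $\varepsilon$ is defined on $[0,1]$. If $\gamma$ does not extend, then $\|\gamma'(s)\|\geq\varepsilon/(b-s)$ for all $s$. By Lemma \ref{hess},
$$
(f\circ\gamma)''(s)\geq\frac{\delta\varepsilon^2}{(b-s)^2}
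$$
outside a discrete set. Integrating twice gives $f(\gamma(s))\rightarrow\infty$ as $s\rightarrow b$, which is a contradiction.
\end{pf}

\subsection{The developing map}

Let $\widetilde X=\widetilde M\times(0,\infty)$ be the universal cover, and let $\dev:\widetilde X\rightarrow\R^{n+1}\setminus\{0\}$ be the developing map obtained by continuing one of the charts. It commutes with scaling. The two previous lemmas also hold on $\widetilde X$.

Fix $o\in\widetilde X$ and identify $T_o\widetilde X$ with $\R^{n+1}$ by means of $\dev$. The domain $U$ of the exponential map at $o$ is open and star-shaped, and
\begin{equation}\label{devexp}
\dev(\exp w)=\dev(o)+w\qquad\text{for }w\in U\,.
\end{equation}
In particular $\exp$ is an open embedding which maps segments to geodesics. So $F=f\circ\exp$ is convex along segments in $U$. Lemma \ref{blowup} takes the following form:
\begin{equation}\label{ext}
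\text{if } [0,1)\cdot w\subset U \text{ and } F \text{ is bounded above on this set, then } w\in U\,.
\end{equation}

\begin{lemma}\label{Uconvex}
The set $U$ is convex.
\end{lemma}
\begin{pf}
Let $u,v\in U$, let $\Delta$ be the convex hull of $\{0,u,v\}$, and let $K$ be the maximum of $F$ on $[0,u]\cup[0,v]$. Let $r_0>0$ be the supremum of all $r\leq1$ with $r\Delta\subset U$. For $r<r_0$ each point of $r\Delta$ lies on a segment $[r'u,r'v]\subset U$, hence $F\leq K$ on $r\Delta$. By (\ref{ext}) we obtain $r_0\Delta\subset U$. Since $U$ is open and $\Delta$ is compact, $r_0=1$.
\end{pf}

\begin{lemma}\label{onto}
We have $\exp(U)=\widetilde X$.
\end{lemma}
\begin{pf}
The image is open, and we show that it is closed. Let $y$ lie in its closure. Using a convex chart around $y$, we find a geodesic $\gamma:[0,1]\rightarrow\widetilde X$ with $\gamma(0)\in\exp(U)$ and $\gamma(1)=y$. Put $w(s)=\dev(\gamma(s))-\dev(o)$, and let $s_0>0$ be the supremum of all $s\leq1$ with $w([0,s])\subset U$. Since $\dev$ is a local homeomorphism, (\ref{devexp}) gives $\exp w(s)=\gamma(s)$ for $s<s_0$.

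Let $K$ be an upper bound for $f$ on $\{o\}\cup\gamma([0,1])$. By convexity, $F(rw(s))\leq K$ for $r\in[0,1]$ and $s<s_0$. For $r<1$ the point $rw(s_0)$ lies in $U$, because $U$ is open and convex, contains $0$, and has $w(s_0)$ in its closure. By continuity $F(rw(s_0))\leq K$. Now (\ref{ext}) yields $w(s_0)\in U$. Hence $s_0=1$ and $y=\exp w(1)$.
\end{pf}

\begin{thm}[convexity]\label{convex}
Let $M$ be a hyperbolic book and $\lambda\in\B$. Then the bent structure is a convex projective structure. It is strictly convex if $\vartheta\geq2\pi$.
\end{thm}
\begin{pf}
By (\ref{devexp}) and the last two lemmas, $\dev$ is a homeomorphism onto the open convex set $C=\dev(o)+U$. This set is a cone, since $\dev$ commutes with scaling.

Suppose that $C$ contains a complete line. Along it $t$ is positive and concave, hence constant. Then $f$ is constant as well, contrary to Lemma \ref{hess}. So $C$ contains no line, and being open and convex it has no line in its closure either. Thus $\widetilde M=\widetilde X/\R_+$ is mapped homeomorphically onto an open set $\Omega\subset\R P^n$ which is bounded and convex in an affine chart, and $M=\Omega/\hol_\lambda(\pi_1M)$.

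The last assertion follows from Lemma \ref{wordhyp} and Benoist's theorem quoted in the introduction, cf.~\cite[Thm.~1.1]{Be1}.
\end{pf}

\section{Solutions of the closing condition}

It remains to study the set $\B$, which depends only on the angles. We begin with the case relevant to branched covers.

\subsection{The case of equal angles and large cone-angle}

\begin{prop}\label{explicit}
Let $N=2k$ and $\alpha_i=\alpha$ for all $i$, where $\pi/k\leq\alpha<\pi/2$. Define $\tau\geq0$ by $\cosh\tau=\cos(\pi/k)/\cos\alpha$. Then the vector
$$
\lambda_2=\ldots=\lambda_{k+1}=e^{2\tau}\,,\qquad\lambda_{k+2}=\ldots=\lambda_{2k}=\lambda_1=e^{-2\tau}
$$
is admissible.
\end{prop}
\begin{pf}
The matrices $T_\pm=e^{\mp\tau}R_\alpha D(e^{\pm2\tau})$ have determinant $1$ and trace
$$
2\cos\alpha\cosh\tau=2\cos(\pi/k)\,.
$$
Moreover $p(0),T_\pm p(0)$ is a positively oriented basis. Hence $T_+$ and $T_-$ are conjugate to $R_{\pi/k}$ in $\GL^+_2(\R)$, and in particular $T_\pm^k=-I$.

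For $0\leq j\leq k$ we have $A_{j+1}=e^{j\tau}T_+^j$. So the first $k$ sectors are bounded by the rays through $T_+^jp(0)$ and tile the upper half-plane, and $A_{k+1}=-e^{k\tau}I$. In the same way $A_{k+j+1}=-e^{(k-j)\tau}T_-^j$. So the remaining sectors tile the lower half-plane, and $A_{2k+1}=I$.
\end{pf}

For example, the double branched cover with $m=3$ has $12$ pages, and the bending factors are $5+2\sqrt6$ and $5-2\sqrt6$.

\subsection{The general case}

In this section all $\alpha_i$ are acute, so that $0<c_i<1$. Let
$$
\mathcal F=\Bigl\{\beta\in\R^N\,\Big\vert\,\beta_i>0,\ \beta_{i-1}+\beta_i<\pi\text{ for all }i,\ \sum_i\beta_i=2\pi\Bigr\}\,.
$$
This is a convex set. For $\beta\in\mathcal F$ choose unit vectors $e_1,\ldots,e_N\in\R^2$ such that $\beta_i$ is the counterclockwise angle from $e_i$ to $e_{i+1}$. Then
\begin{equation}\label{fan}
e_i=a_ie_{i-1}+b_ie_{i+1}\,,\qquad
a_i=\frac{\sin\beta_i}{\sin(\beta_{i-1}+\beta_i)}\,,\quad
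b_i=\frac{\sin\beta_{i-1}}{\sin(\beta_{i-1}+\beta_i)}\,,
\end{equation}
and $a_i,b_i>0$. We define an $N\times N$ matrix $P=P(\beta)$ by
$$
(Ph)_i=c_{i-1}a_i\,h_{i-1}+c_ib_i\,h_{i+1}\,.
$$
It is nonnegative and irreducible. By the Perron--Frobenius theorem its spectral radius $\rho(\beta)$ is an eigenvalue with a positive eigenvector. The function $\rho$ is continuous on $\mathcal F$.

\begin{lemma}\label{perron}
If $\rho(\beta)=1$ for some $\beta\in\mathcal F$, then $\B\neq\emptyset$.
\end{lemma}
\begin{pf}
Let $h$ be a positive vector with $Ph=h$, and put $x_i=e_i/h_i$. Then (\ref{fan}) reads
$$
h_ix_i=a_ih_{i-1}x_{i-1}+b_ih_{i+1}x_{i+1}\,.
$$
Substituting $h_i=(Ph)_i$ on the left, we obtain
$$
b_ih_{i+1}(x_{i+1}-c_ix_i)=a_ih_{i-1}(c_{i-1}x_i-x_{i-1})\,.
$$
This is (\ref{three}) with
$$
\lambda_i=\frac{s_{i-1}\,a_i\,h_{i-1}}{s_i\,b_i\,h_{i+1}}>0\,,
$$
and Lemma \ref{polygon} applies.
\end{pf}

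\begin{lemma}\label{large}
If $N\geq5$, then $\rho$ is unbounded on $\mathcal F$.
\end{lemma}
\begin{pf}
Put $\beta_N=\beta_1=\pi/2-\varepsilon$, and $\beta_i=(\pi+2\varepsilon)/(N-2)$ for all other $i$. Since $\pi/(N-2)<\pi/2$, this lies in $\mathcal F$ for small $\varepsilon>0$. As $\varepsilon\rightarrow0$ we have $b_1=\cos\varepsilon/\sin2\varepsilon\rightarrow\infty$, while $a_2\geq\sin\beta_2$ stays away from $0$. The spectral radius of a nonnegative matrix is at least that of any principal submatrix. Using the indices $1$ and $2$ we get $\rho(\beta)\geq c_1\sqrt{b_1a_2}\rightarrow\infty$.
\end{pf}

\begin{lemma}\label{small}
If $N\geq6$, then $\rho(\beta)<1$ for some $\beta\in\mathcal F$.
\end{lemma}
\begin{pf}
Put $\beta_1=\beta_3=\beta_5=(2\pi-(N-3)\varepsilon)/3$, and $\beta_i=\varepsilon$ for all other $i$. Since $N\geq6$, no two of the indices $1,3,5$ are cyclically adjacent. So for each $i$ one of $\beta_{i-1},\beta_i$ equals $\varepsilon$, and for small $\varepsilon$ the other one is less than $2\pi/3$. Hence $\beta\in\mathcal F$ for small $\varepsilon$, and
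$$
a_i+b_i=\frac{\cos\frac12(\beta_i-\beta_{i-1})}{\cos\frac12(\beta_i+\beta_{i-1})}\longrightarrow1\qquad\text{as }\varepsilon\rightarrow0\,.
$$
The spectral radius is at most the largest row sum, and therefore
$$
\rho(\beta)\leq\max_ic_i\cdot\max_i\,(a_i+b_i)<1
$$
for small $\varepsilon$.
\end{pf}

\begin{prop}\label{exist}
If $N\geq6$ and all $\alpha_i$ are acute, then $\B\neq\emptyset$.
\end{prop}
\begin{pf}
Since $\mathcal F$ is connected, $\rho$ takes the value $1$ by Lemma \ref{large} and Lemma \ref{small}. Now apply Lemma \ref{perron}.
\end{pf}

\subsection{The exceptional cases}

\begin{lemma}\label{none}
Suppose that $\B\neq\emptyset$. If all $\alpha_i$ are acute, then $N\geq5$. If all $\alpha_i$ equal $\pi/2$, then $N=4$.
\end{lemma}
\begin{pf}
Let $x_i$ and $\beta_i$ be as in Lemma \ref{polygon}. With $\mu_i=\lambda_is_i/s_{i-1}>0$, equation (\ref{three}) becomes
$$
x_{i+1}+\mu_ix_{i-1}=(c_i+\mu_ic_{i-1})\,x_i\,.
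$$
Hence $\det(x_{i-1},x_{i+1})=(c_i+\mu_ic_{i-1})\det(x_{i-1},x_i)$. So $\beta_{i-1}+\beta_i<\pi$ in the first case and $\beta_{i-1}+\beta_i=\pi$ in the second. Summing over $i$ gives $4\pi<N\pi$ and $4\pi=N\pi$ respectively.
\end{pf}

\section{The space of bent structures}

\subsection{Local structure}

\begin{prop}\label{smooth}
Let all $\alpha_i$ be acute and $\vartheta\neq2\pi$. Then $\B$ is empty or a real-analytic submanifold of $(0,\infty)^N$ of dimension $N-4$.
\end{prop}
\begin{pf}
Let $\Phi(\lambda)=A_{N+1}\in\GL_2(\R)$. On $\Phi^{-1}(I)$ the sum of the angles of the sectors $A_iS_i$ is a multiple of $2\pi$ and depends continuously on $\lambda$. So $\B$ is open in $\Phi^{-1}(I)$, and it suffices to show that $\Phi$ is a submersion at each $\lambda\in\B$.

By (\ref{rec}), at such a point
$$
\lambda_i\frac{\partial\Phi}{\partial\lambda_i}=A_i\,\diag(0,1)\,A_i^{-1}\,.
$$
Suppose that a matrix $Z\neq0$ is orthogonal to all of these with respect to the trace form. Then
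$$
A_i^{-1}ZA_i=\begin{pmatrix}\sigma&u_i\\ v_i&0\end{pmatrix}\qquad\text{with }\sigma=\tr Z\text{ and }u_iv_i=-\det Z\,.
$$
Conjugating this matrix by $R_{\alpha_i}$ produces the lower right entry $\sigma s_i^2-(u_i+v_i)s_ic_i$. Conjugation by $D(\lambda_{i+1})$ does not change this entry, so it vanishes, and
\begin{equation}\label{sum}
u_i+v_i=\sigma\tan\alpha_i\,.
\end{equation}
Using (\ref{sum}), the upper right and lower left entries after conjugation by $R_{\alpha_i}$ are $-v_i$ and $-u_i$. Hence
\begin{equation}\label{step}
u_{i+1}=-\lambda_{i+1}v_i\,,\qquad v_{i+1}=-u_i/\lambda_{i+1}\,.
\end{equation}

Assume first that $\det Z\leq0$. Replacing $Z$ by $-Z$ if necessary, we have $\sigma\geq0$. Then $u_iv_i\geq0$ and $u_i+v_i\geq0$, so all $u_i$ and $v_i$ are nonnegative. By (\ref{step}) they vanish, and by (\ref{sum}) so does $\sigma$. This contradicts $Z\neq0$.

Assume now that $\det Z>0$. Then $u_i$ and $v_i$ have opposite signs, and by (\ref{step}) all $u_i$ have the same sign. We may assume $u_i>0>v_i$. From (\ref{step}) and (\ref{det}) we get $\prod u_i=\prod|v_i|$. By (\ref{sum}) all differences $u_i-|v_i|$ have the sign of $\sigma$, so $\sigma=0$. Thus $u_i=|v_i|=\sqrt{\det Z}$, and (\ref{step}) gives $\lambda_i=1$ for all $i$. But then the $A_i$ are rotations and $\vartheta=2\pi$, which we have excluded.
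\end{pf}

\subsection{Holonomy}

Let $Q$ be a component of the complement of the pages in a hyperbolic book $M$. Its metric completion $\overline Q$ is a compact hyperbolic manifold with totally geodesic faces and dihedral angles less than $\pi$. So the universal cover of $\overline Q$ is a closed convex set $K\subset\Hyp^n$, on which the holonomy group $\Gamma_Q$ acts cocompactly. The limit set $\Lambda$ of $\Gamma_Q$ is the ideal boundary of $K$.

\begin{lemma}\label{centralizer}
If $Q$ is adjacent to $\Sigma$, then the centralizer of $\Gamma_Q$ in $\PGL_{n+1}(\R)$ is trivial.
\end{lemma}
\begin{pf}
We first show that $\Lambda$ spans $\R P^n$. Since $\Sigma$ is closed and totally geodesic, the corners of $K$ are pairwise disjoint complete subspaces of codimension $2$. Let $L$ be one of them. It is spanned by its ideal boundary, since $n\geq3$. Consider one of the two faces containing $L$, and follow a geodesic in this face which leaves $L$ orthogonally. Either it stays in the face forever, or it reaches another corner. In both cases the face has an ideal point which is not an ideal point of $L$. Hence the span of $\Lambda$ contains the two distinct hyperplanes supporting these faces, and the claim follows. In particular $\Gamma_Q$ is non-elementary.

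Let $g$ centralize $\Gamma_Q$. It fixes the attracting fixed point of every loxodromic element, and these points are dense in $\Lambda$. So $\Lambda$ lies in the fixed point set of $g$. This set is a finite disjoint union of projective subspaces, which are permuted by $\Gamma_Q$. A subgroup of finite index preserves each of them and acts minimally on $\Lambda$. Therefore $\Lambda$ lies in a single one, which must be $\R P^n$.
\end{pf}

\begin{prop}\label{inject}
The representation $\hol_\lambda:\pi_1M\rightarrow\PGL_{n+1}(\R)$ depends continuously on $\lambda\in\B$. If $\hol_\lambda$ and $\hol_\mu$ are conjugate, then $\lambda=\mu$.
\end{prop}
\begin{pf}
Every element of $\pi_1M$ is represented by a loop which avoids $\Sigma$ and is transverse to the pages. Its holonomy is a product of fixed elements of $\Or(n,1)$ and of factors $B_\nu(\lambda_i)^{\pm1}$, one for each crossing. This proves continuity.

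Fix $i$, choose a base point on $V_i\setminus\Sigma$ close to $\Sigma$, and normalize the holonomy by a chart of type II at this point. Let $Q$ and $Q'$ be the components on the negative and on the positive side of $V_i$; they may coincide. On $\pi_1Q$ the representation $\hol_\lambda$ equals the hyperbolic holonomy. On $\pi_1Q'$ it equals the hyperbolic holonomy conjugated by $B_\nu(\lambda_i)$.

If $g$ conjugates $\hol_\lambda$ to $\hol_\mu$, then $g$ centralizes $\Gamma_Q$, and so $g=1$ by Lemma \ref{centralizer}. Then $B_\nu(\lambda_i/\mu_i)$ centralizes $\Gamma_{Q'}$. By the same lemma it is projectively trivial, which means $\lambda_i=\mu_i$.
\end{pf}

\subsection{The main results}

We can now prove the statements of the introduction.

\medskip\noindent\textit{Proof of Theorem \ref{main}.}
The set $\B$ is non-empty by Proposition \ref{exist}. By Theorem \ref{convex} each of its points defines a convex projective structure on $M$, which is strictly convex if $\vartheta\geq2\pi$. If $\vartheta\neq2\pi$, then $\B$ is a real-analytic manifold of dimension $N-4$ by Proposition \ref{smooth}. The holonomies vary continuously and are pairwise non-conjugate by Proposition \ref{inject}.
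\hfill q.e.d.

\medskip\noindent\textit{Proof of Theorem \ref{GTthm}.}
Here $N=2k$ and $\alpha_i=\pi/m$. If $k=m$, then $(1,\ldots,1)$ is admissible. If $k,m\geq3$, then $\B\neq\emptyset$ by Proposition \ref{exist}. In the remaining cases either $k=2<m$ or $m=2<k$, and $\B=\emptyset$ by Lemma \ref{none}. Convexity is Theorem \ref{convex}.
\hfill q.e.d.

\medskip\noindent\textit{Proof of Corollaries \ref{covers} and \ref{pinching}.}
For $m\geq3$ and $d\geq2$ the book $M_{dm,m}$ has $2dm\geq12$ pages, acute angles and cone-angle $2\pi d>2\pi$. So Corollary \ref{covers} is a special case of Theorem \ref{main}, and the explicit structure mentioned after it is given by Proposition \ref{explicit}. For Corollary \ref{pinching} fix $V$ with $m=3$ and choose $d$ as large as Theorem \ref{GTpinching} requires.
\hfill q.e.d.

\end{document}
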